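\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmapp}{Theorem \ref{app}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}
\title[L-S category and cup-length of $\SO(n)$]{On the gap between Lusternik-Schnirelmann category and cup-length of $\SO(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
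\begin{abstract}
The L-S category of $\SO(n)$ equals its mod $2$ cup-length for $n\le10$, and Iwase, Kikuchi and Miyauchi suggested that this holds for all $n$. We show that it fails for $n=11$, and for every $n\ge11$ with at most sixteen exceptions, none larger than $2050$. We also prove $\cat(\SO(n))\ge\frac32n\log_2n-O(n\log\log n)$, a bound asymptotic to three times the cup-length.
\end{abstract}
\maketitle

\section{Introduction}
Cohomology has coefficients in $\F$ unless others are shown, and $\Sq=\sum_i\Sq^i$. Call a subset of a space $X$ categorical if its inclusion is null-homotopic. The Lusternik-Schnirelmann category $\cat(X)$ is one less than the smallest number of categorical open sets needed to cover $X$. Its relation to the projective spaces $P^q\Omega B$ of a loop space will be used in the following form.

\begin{thm}[Ganea \cite{Ganea}]\label{ganea}
Let $B$ be a connected CW complex and $U$ a paracompact space. If a map $U\to B$ is null-homotopic on each member of an open covering by $q+1$ sets, then it lifts up to homotopy to $P^q\Omega B$.
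\end{thm}

The cup-length, that is, the greatest length of a non-zero product of classes of positive degree, is a lower bound for the category. Recall from \cite{MT} that $R=H^*(\SO)$ has generators $x_j$ of degree $j\ge1$ with
\[
x_{2j}=x_j^2,\qquad \Sq^ix_j=\tbinom ji x_{i+j},
\]
that it is polynomial on the $x_l$ with $l$ odd, and that $H^*(\SO(n))=R/(x_j:j\ge n)$. Given $n$, let $P_j\ge1$ be the least power of $2$ with $jP_j\ge n$. Then $H^*(\SO(n))=\bigotimes_{l\text{ odd}}\F[x_l]/(x_l^{P_l})$, and the cup-length is
\[
c(n)=\sum_{l\text{ odd}}(P_l-1)=\tfrac12n\log_2n+O(n).
\]

The equality $\cat(\SO(n))=c(n)$ was proved for $n=5$ by James and Singhof \cite{JS}, for $n\le9$ by Iwase, Mimura and Nishimoto \cite{IMN}, and for $n=10$ by Iwase, Kikuchi and Miyauchi \cite{IKM}, who suggested that it holds for all $n$. We know of no earlier lower bound larger than $c(n)$ for any $n$. Here we prove two.

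\begin{thm}\label{thmA}
If $J\ge8$ is a power of $2$ and $J+3\le n\le2J$, then $\cat(\SO(n))\ge c(n)+2$.
\end{thm}

Let $\alpha(a)$ be the number of ones in the binary expansion of $a$, and put
\[
\cJ_L=\{j\ge L: j<2L\text{ or $j$ is odd}\},\qquad c_L(n)=\sum_{j\in\cJ_L}(P_j-1).
\]

\begin{thm}\label{thmB}
Let $a,k\ge1$ and $s=k\alpha(a)-\alpha(ka)$. Suppose that $2^e$ divides $a$ and $2^{k-1}s<2^e$. If $n\ge2(a+2^e)$ and $3\le L<n$, then
\[
\cat(\SO(n))\ge 2ka+c_L(n)-\frac{kn}{L}-sP_L .
\]
\end{thm}

They have the following consequence.

\begin{thmapp}
\textup{(1)} $\cat(\SO(n))\ge c(n)+2$ for every $n\ge11$, except possibly for $n=2^h+1$ and $n=2^h+2$ with $4\le h\le11$.

\textup{(2)} $\cat(\SO(n))\ge c(n)+n\log_2n-O(n\log\log n)$. In particular $\liminf_{n\to\infty}\cat(\SO(n))/c(n)\ge3$.
\end{thmapp}

Thus $n=11$ is the smallest counterexample: $\cat(\SO(11))\ge25$, while $c(11)=23$. We do not decide the sixteen values excluded in (1), and we prove no upper bounds.

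The proof of Theorem \ref{thmA} is a Poincar\'e dual form of the module weight argument of Iwase and Kono \cite{IK} for $\mathrm{Spin}(9)$. For the use of duality in L-S theory, compare \cite{FHL}. Theorem \ref{thmB} uses the obstruction to axial maps of Astey \cite{Astey} and Davis \cite{Davis}, with $k$ factors in place of two. The $BP$-theory of products of several projective spaces is studied in \cite{JW} and applied to topological complexity in \cite{DavisTC}. The ring in Section \ref{euler} is a connective version of Drinfeld's ring of level structures \cite{Drinfeld}.

Section \ref{cover} extracts an equation in $H^*(\SO(n))$ from a small categorical covering, and Section \ref{proofA} shows that it has no solution. Sections \ref{euler} and \ref{stiefel} give two estimates that are compared, by means of Adams filtration, in Section \ref{proofB}. Theorem \ref{app} is deduced in Section \ref{appli}.

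\section{Cohomology class associated with a covering}\label{cover}
From now on $X=\SO(n)$, $d=\dim X$, $H=H^*(X)$, $c=c(n)$ and $x=x_1$. Evaluation on the fundamental class is written $\langle\,\cdot\,\rangle$. Since $X$ is parallelizable, $\langle\Sq\,a\rangle=\langle a\rangle$. Let $\xi$ be the real line bundle with $w_1(\xi)=x$. Multiplying the maps $\RP^{n-1}\to X$ defined by reflections gives maps
\begin{equation}\label{fmap}
f:(\RP^{n-1})^k\to X,\qquad f^*\xi=\xi_1\otimes\dots\otimes\xi_k,
\end{equation}
where the $\xi_i$ are the Hopf bundles.

In this section and the next, a monomial is a monomial in the $x_l$ with $l$ odd, and its \emph{order} is its number of factors. Steenrod squares do not lower the order, and order and degree have the same parity. Let $R^{>q}\subset R$ be spanned by the monomials of order $>q$.

\begin{lem}\label{lift}
Let $U\subset X$ be a union of $q$ categorical open sets. Then $R^{>q}\to H$ has a lift $\pi:R^{>q}\to H^*(X,U)$ commuting with $\Sq$ such that, for monomials in $R^{>q}$,
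\begin{enumerate}
\item $\pi(\mu\mu')\in H^*(X,U)\cdot\mu'$ if $\ord\mu\ge q$;
\item $\pi(x_l^{P_l}\mu)=0$ if $\ord\mu\ge q-1$.
\end{enumerate}
\end{lem}
\begin{proof}
A null-homotopy of the $i$-th set $W$ gives a retraction $X\cup CW\to X$. This induces a lift $s_i:H^{>0}\to H^*(X,W)$ which commutes with $\Sq$ and satisfies $s_i(ab)=s_i(a)b$. Write a monomial of order $>q$ as $a_1\cdots a_qb$ with all $a_i\ne1$, and send it to $s_1(a_1)\cdots s_q(a_q)b$. A factor may be moved between $b$ and any $a_i$, provided $a_i$ does not become $1$. As there is a spare factor, such moves connect any two factorizations. So $\pi$ is well defined, and it commutes with $\Sq$ by the Cartan formula. Part (1) is clear. For (2) take $a_1=x_l^{P_l}$, which is zero in $H$.
\end{proof}

Let $n\ge11$ and let $J$ be the power of $2$ with $J<n\le2J$. Thus $P_1=2J$ and $P_5\ge4$. Let $S\to X$ be the sphere bundle of $2J\xi$. Since $x^{2J}=0$, we have $H^*(S)=H\oplus Hy$ for a class $y$ of degree $2J-1$, and
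\[
\Sq\,y=(1+x)^{2J}y+\theta=y+\theta\qquad\text{for some }\theta\in H.
\]
Any such $y$ may be used in the following proposition.

\begin{prop}\label{key}
Let $\delta,D$ be positive integers such that
\begin{enumerate}
\item[(i)] $\delta\ge J$ or $4\delta\ge2J+2P_3-7$,
\item[(ii)] $\lfloor(\delta-2)/5\rfloor+P_3\le\delta+1$,
\item[(iii)] $\lfloor(\delta+D)/3\rfloor+P_5\le\delta+1$,
\end{enumerate}
and put $\nu=2J+\delta$. If $\cat(X)\le c+1$, then there is $\eta\in H^{\nu-1}$, a sum of monomials of order $>\delta$, with
\begin{equation}\label{eta}
\Sq\,\eta=(1+x)^\delta(\eta+x^\delta\theta)\quad\text{in degrees}\le\nu-1+D.
\end{equation}
\end{prop}
\begin{proof}
Cover $X$ by categorical open sets $W_0,\dots,W_{c+1}$. Let $V$ be the union of the first $2J$ of them and $U$ the union of the other $q=c+2-2J$. Choose unit sections $\sigma_i$ of $\xi$ over $W_i$ and continuous functions $\rho_i\ge0$ that are positive exactly on $W_i$. Normalizing $(\rho_i\sigma_i)_{i<2J}$ gives a section of $S$ over $V$. Let $y_V$ be the pull-back of $y$. Over $W_0$ the section is homotopic to $(\sigma_0,0,\dots,0)$, which is a lift to $\mathrm{Spin}(n)$ of a null-homotopic map. Hence $y_V|_{W_0}=0$.

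Using the product $H^*(V)\otimes H^*(X,U)\to H^*(V,V\cap U)\cong H^*(X,U)$, define $\varphi(\mu)=\langle y_V\pi(\mu)\rangle$ for $\mu\in R^{>q}$. Applying $\Sq$ gives
\begin{equation}\label{phi}
\varphi(\mu)=\varphi(\Sq\,\mu)+\langle\theta\,\Sq\,\mu\rangle .
\end{equation}
If $\ord\mu\ge c+1=q+2J-1$, then by Lemma \ref{lift}(1) the class $\pi(\mu)$ comes from $H^*(X,W_1\cup\dots\cup W_{c+1})$. Then $\varphi(\mu)$ depends only on $y_V|_{W_0}$, so
\begin{equation}\label{high}
\varphi(\mu)=0\quad\text{if }\ord\mu\ge c+1.
\end{equation}

Call a monomial \emph{reduced} if it divides $\omega=\prod_l x_l^{P_l-1}$. The reduced monomials form a basis of $H$ in which $g$ is dual to $\omega/g$. A reduced monomial of degree $\le\nu-1+D$ has order at most $F=2J-1+\lfloor(\delta+D)/3\rfloor$, and $F\le\nu-P_5$ by (iii). So if $g$ is reduced and of degree $\ge d-\nu+1-D$, then $\ord g\ge c-F$ and $x^\delta g\in R^{>q}$.

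Define $\eta$ by $\langle\eta g\rangle=\varphi(x^\delta g)$ for reduced $g$ of degree $d-\nu+1$. By \eqref{high}, the monomials in $\eta$ have order $\ge\delta$, and by parity they have order $>\delta$.

We claim that $\varphi(x^\delta g')=0$ for every non-reduced monomial $g'$ of degree $d-\nu+1$ and order $\ge c-F$. Write $\omega/g'=\prod x_l^{b_l}$ and $b=\sum b_l$. Then
\[
b_l\le P_l-1,\qquad\sum l\,b_l=\nu-1,\qquad b=c-\ord g'\le F,
\]
and some $b_l$ is negative. Let $l$ be the largest such index.
\begin{itemize}
\item If $l\ge5$, then $b+P_l\le F+P_5\le\nu$.
\item If $l=3$, then $5b\le\nu-1+4b_1+2b_3\le5(2J-1)+\delta-2$, so $b+P_3\le\nu$ by (ii).
\item If $l=1$, then $3b\le\nu-3$ and $5b\le\nu-7+2P_3$. So $b\le\delta$ by (i), that is, $b+P_1\le\nu$.
\end{itemize}
In fact $b+P_l\le\nu-1$. For even $P_l$ this follows from $b\equiv\nu-1\pmod2$, and for $P_l=1$ from $F\le\nu-4$. Therefore $x^\delta g'=x_l^{P_l}\mu$ with $\ord\mu=\delta+c-b-P_l\ge q-1$. Lemma \ref{lift}(2) now proves the claim.

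Take $\mu=x^\delta g$ in \eqref{phi}, with $g$ reduced and of degree $\ge d-\nu+1-D$. By the claim,
\[
\langle\Sq\,\eta\cdot\Sq\,g\rangle=\langle\eta g\rangle=\langle(1+x)^\delta(\eta+x^\delta\theta)\,\Sq\,g\rangle .
\]
The classes $\Sq\,g$ span $H^{\ge d-\nu+1-D}$, so \eqref{eta} follows by Poincar\'e duality.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{proofA}
Two lemmas are needed. The first computes $\theta$.

\begin{lem}\label{even}
Let $H^*(Y;\Z)$ be free, of finite type and concentrated in even degrees. Let $\lambda$ be a complex line bundle over $Y$ with $c_1(\lambda)^J=2\beta$. Then the sphere bundle of $J\lambda$ has a class $y$, restricting to the generator of the fibre, with $\Sq\,y=y+\beta$.
\end{lem}
\begin{proof}
The odd-degree part of its cohomology is $H^*(Y)y$. So for $i>0$ we have $\Sq^{2i}y=\binom Jic_1(\lambda)^iy=0$ and $\Sq^{2i+1}y=\Sq^1\Sq^{2i}y=0$. The integral Gysin sequence gives $\Sq^1y=\beta$.
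\end{proof}

In the second lemma $u,v,w$ have degree $1$, so that $\Sq\,t=t+t^2$ for every linear form $t$.

\begin{lem}\label{relation}
There are $g_i\in u^{-2}v^{-3}w^{-5}\,\F[u,v,w]$ of degree $-2-i$, for $i=1,2,4,8$, such that $\sum_i\Sq^ig_i=0$ and $(uvw)^{-1}$ has coefficient $1$ in $g_1$.
\end{lem}
\begin{proof}
Denote a monomial by its three exponents, with a bar for a minus sign. Compute modulo the monomials whose exponents are all even. Take $g_8=\bar2\bar3\bar5$, so that
\[
\Sq^8g_8\equiv6\bar3\bar5+4\bar3\bar3+\bar2\bar33+21\bar5+01\bar3+\bar25\bar5 .
\]
Let $g_4,g_2,g_1$ be the sums of the monomials $\mu$ listed below for $i=4,2,1$.
{\small
\[
\begin{array}{c|c|l||c|c|l}
i&\mu&\Sq^i\mu&i&\mu&\Sq^i\mu\\\hline
4&\bar2\bar1\bar3&2\bar1\bar3+\bar23\bar3+\bar2\bar11+01\bar3&2&2\bar1\bar5&4\bar1\bar5+21\bar5+2\bar1\bar3\\
4&\bar2\bar3\bar1&2\bar3\bar1+\bar21\bar1+\bar2\bar33+0\bar31&2&\bar23\bar5&03\bar5+\bar25\bar5+\bar23\bar3\\
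4&\bar1\bar2\bar3&3\bar2\bar3+\bar12\bar3+\bar1\bar21+10\bar3&2&\bar2\bar1\bar1&0\bar1\bar1+\bar21\bar1+\bar2\bar11\\
4&1\bar2\bar5&12\bar5+10\bar3&2&2\bar3\bar3&4\bar3\bar3\\
4&\bar1\bar1\bar4&3\bar1\bar4+\bar13\bar4+\bar1\bar10+11\bar4&2&\bar2\bar31&0\bar31\\
1&5\bar3\bar5&6\bar3\bar5+5\bar2\bar5+5\bar3\bar4&2&3\bar2\bar5&5\bar2\bar5+30\bar5+3\bar2\bar3\\
1&3\bar1\bar5&4\bar1\bar5+30\bar5+3\bar1\bar4&2&\bar12\bar5&12\bar5+\bar14\bar5+\bar12\bar3\\
1&\bar13\bar5&03\bar5+\bar14\bar5+\bar13\bar4&2&\bar1\bar2\bar1&1\bar2\bar1+\bar10\bar1+\bar1\bar21\\
1&1\bar3\bar1&2\bar3\bar1+1\bar2\bar1+1\bar30&2&3\bar3\bar4&5\bar3\bar4\\
1&\bar1\bar1\bar1&0\bar1\bar1+\bar10\bar1+\bar1\bar10&2&\bar1\bar30&1\bar30\\
&&&2&\bar11\bar4&11\bar4
\end{array}
\]}
Each monomial in these images occurs exactly twice. So $\sum\Sq^ig_i$ is a sum of monomials $u^av^bw^e$ with even exponents. Each of them equals $\Sq^1(u^av^{b-1}w^e)$, where $b-1\ge-3$, and we add these terms to $g_1$.
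\end{proof}

Now suppose that $\cat(X)\le c+1$. Choose $\delta$ and $D$ from the following table. In each row, conditions (i)--(iii) of Proposition \ref{key} follow from the listed values of $P_3$ and $P_5$.
\[
\begin{array}{c|l|c|c|c|c}
&\text{range}&P_3&P_5&\delta&D\\\hline
\text{(a)}&n=11,12&4&4&8&4\\
\text{(b)}&J\ge16,\ J+3\le n\le J+4&J/2&J/4&J-5&8\\
\text{(c)}&J=8,\ 13\le n\le16&8&4&J&8\\
\text{(c)}&J\ge16,\ J+5\le n\le3J/2&J/2&\le J/2&J&8\\
\text{(d)}&J\ge16,\ 3J/2<n\le2J&J&J/2&5J/4&15
\end{array}
\]

\subsection*{Case (a)}
The integral cohomology of $Y=\SO(11)/\mathrm U(5)$ is free, with generators $e_i$ of degree $2i$ which pull back to $x_{2i}$ mod $2$. Up to signs they satisfy $e_1^2=e_2$, $e_2^2=2e_1e_3-e_4$ and $e_4^2=2e_3e_5$ (see \cite[Chapter III, \S6]{MT}). Hence $e_1^8\equiv2e_3e_5\pmod4$. The line bundle with Chern class $e_1$ pulls back to $\xi\otimes\mathbb C$. By Lemma \ref{even} we can choose $y$ over $\SO(11)$ with $\theta=x_3^2x_5^2$. If $n=12$, choose $y$ extending this class, which is possible because restriction is onto in cohomology, and restrict $\eta$ to $\SO(11)$.

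For this case only, write $a,b,g,k$ for $x_3,x_5,x_7,x_9$. In $H^*(\SO(11))$ we have $x^{16}=a^4=b^4=g^2=k^2=0$ and
\begin{align*}
\Sq\,a&=a+x^4+b+a^2,&\Sq\,b&=b+a^2+k+b^2,\\
\Sq\,g&=g+x^8+k+b^2,&\Sq\,k&=k+b^2.
\end{align*}
The class $\eta$ has degree $23$, its monomials have order $\ge9$, and
\[
\Sq^1\eta=x^8a^2b^2,\qquad\Sq^2\eta=\Sq^4\eta=0.
\]
The monomials allowed in $\eta$ with $x$-exponent at most $10$ are
\begin{gather*}
x^4a^3b^2,\ x^5a^3k,\ x^5ab^3,\ x^5a^2bg,\ x^6abk,\ x^6b^2g,\ x^7gk,\ x^7a^3g,\\
x^7a^2b^2,\ x^8a^2k,\ x^8abg,\ x^8b^3,\ x^9bk,\ x^9a^3b,\ x^{10}a^2g,\ x^{10}ab^2.
\end{gather*}
Let $[\mu]$ be the coefficient in $\eta$ of the monomial $x^j\mu$ from this list. Reading off coefficients in $\Sq^i\eta$ gives ten equations.
\[
\begin{array}{c|l|l}
i&\text{monomial}&\text{equation}\\\hline
1&x^8a^2b^2&[a^2b^2]+[a^2k]+[b^3]+[a^3b^2]=1\\
1&x^{10}a^3b&[a^3b]=0\\
1&x^{10}bk&[bk]+[abk]=0\\
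1&x^6a^3k&[a^3k]+[abk]=0\\
1&x^6ab^3&[ab^3]+[abk]=0\\
2&x^4a^2b^3&[a^3b^2]=0\\
2&x^6b^2k&[abk]+[b^2g]=0\\
2&x^8abk&[abg]+[abk]=0\\
2&x^9a^2b^2&[a^2b^2]+[a^3b]+[bk]+[ab^3]+[a^3k]=0\\
4&x^8b^2k&[a^2k]+[b^3]+[abg]+[abk]+[b^2g]=0
\end{array}
\]
Their sum is $0=1$, a contradiction.

\subsection*{Restriction to three projective spaces}
In the other cases, pull back along \eqref{fmap} to $M=(\RP^{n-1})^3$. Here $H^*(M)=\F[u,v,w]/\mathfrak n$ with $\mathfrak n=(u^n,v^n,w^n)$, and $x=u+v+w$. Apply Lemma \ref{even} to the tensor product of the Hopf bundles over $(\CP^{J-1})^3$, and pull back to $M$. This gives a class $y'$ with
\[
\Sq\,y'=y'+\beta,\qquad\beta=(uv)^J+(uw)^J+(vw)^J.
\]
The pull-back of $y$ is $y'+\zeta$ for some $\zeta\in H^*(M)$. Then $\eta'=f^*\eta+x^\delta\zeta$ satisfies
\begin{equation}\label{etaM}
\Sq\,\eta'=(1+x)^\delta(\eta'+x^\delta\beta)\quad\text{in degrees}\le\nu-1+D.
\end{equation}

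\subsection*{Cases (b) and (c)}
For a Laurent polynomial in $u,v,w$, let $\Res$ be the coefficient of $(uvw)^{-1}$. We have $\Res\circ\,\Sq=\Res$, because $\binom{-1-i}{i}$ is even for $i>0$. Put $G_i=g_i(u,v,x)$ in case (b) and $G_i=g_i(u,v,w)$ in case (c). In both cases $\sum\Sq^iG_i=0$.

Let $\Xi=x^{J-\delta}(uvw)^{-J}$. Then $\Xi G_i$ is a Laurent polynomial in $u,v,w$. Its poles have orders at most $(J+2,J+3,J)$ in case (b) and $(J+2,J+3,J+5)$ in case (c). These are at most $n$, so $\Res(\mathfrak n\,\Xi G_i)=0$.

Represent $\eta'$ by a polynomial and put
\[
\rho=\eta'\,\Xi,\qquad\gamma=x^\delta\beta\,\Xi=x^J(u^{-J}+v^{-J}+w^{-J}).
\]
These have degrees $-1$ and $0$. Now $\Sq\,\Xi=(1+x)^{-\delta}\Xi$, up to terms of relative degree $\ge2J$. So \eqref{etaM} gives $\Sq\,\rho\equiv\rho+\gamma$, modulo $\mathfrak n\Xi$ and terms of degree $\ge8$. Since $\gamma$ is a $J$-th power, also $\Sq^{-1}\rho\equiv\rho+\gamma$. Therefore
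\[
0=\sum_i\Res(\rho\cdot\Sq\,G_i)=\sum_i\Res(\Sq^{-1}\rho\cdot G_i)=\Res(\gamma G_1).
\]

We show that $\Res(\gamma G_1)=1$. In case (c), $\gamma$ is $1$ plus six terms such as $(u/v)^J$. Each of these removes a pole of $G_1$, so $\Res(\gamma G_1)=\Res g_1=1$.

In case (b), only the term $x^Jw^{-J}$ of $\gamma$ produces a pole in $w$. A monomial $u^iv^jx^e$ of $G_1$ can contribute only if $i,j\le-1$, and then $-1\le e\le2$. For $e\ge0$, the power $w^{J-1}$ does not occur in $x^{J+e}$. For $e=-1$ the monomial is $(uvx)^{-1}$, and it contributes $1$. So both cases lead to a contradiction.

\subsection*{Case (d)}
By \eqref{etaM}, the class $\chi=x^\delta y'+\eta'$ satisfies $\Sq\,\chi=(1+x)^\delta\chi$ through relative degree $15$. Hence an operation of degree $\le15$ multiplies $\chi$ by the same factor as it does $x^\delta$. As $\delta$ is even, the Milnor derivations $Q_0,\dots,Q_3$ kill $\chi$. Since $\Sq^i\beta=0$ for $0<i<16$, it follows that
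\[
Q_0\eta'=x^\delta\beta,\qquad Q_j\eta'=0\quad(j=1,2,3).
\]
Write $\prod_t(T+t)=\sum_{j=0}^3d_jT^{2^j}$, the product being over all eight linear forms $t$ in $u,v,w$. Since $Q_jt=t^{2^{j+1}}$, the derivation $\sum d_j^2Q_j$ is zero. So $d_0^2x^\delta\beta=0$ in $H^*(M)$.

But $d_0^2$ is the sum of the six permutations of $u^8v^4w^2$, and
\[
x^\delta\beta=(uvw)^J(u^{J/4}+v^{J/4}+w^{J/4})\quad\text{in }H^*(M).
\]
In the product, $u^{J+8}v^{J+4}w^{J+2+J/4}$ has coefficient $1$, and its exponents are at most $3J/2<n$. This contradiction finishes the proof of Theorem \ref{thmA}.

\section{Euler class associated with real projective spaces}\label{euler}
A map of spectra has Adams filtration $>s$ if it is a composite of $s+1$ maps, each zero in mod $2$ homology. We write $MU$ for $2$-local complex cobordism. We use the following fact from \cite[Chapter V]{EKMM} and \cite{Strickland}. If $\cR$ is a commutative $S$-algebra with even homotopy, then its quotient by a regular sequence of non-zero-divisors has the corresponding quotient as homotopy, and admits a unital $\cR$-bilinear product.

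Let $a,k,s,e$ be as in Theorem \ref{thmB}, and put
\[
N=ka,\qquad m=a+2^{k-1}s<a+2^e,\qquad M=(\RP^{2m+1})^k.
\]
Let $z\in MU^2(M)$ be the Euler class of $\xi_1\otimes\dots\otimes\xi_k\otimes\mathbb C$.

\begin{prop}\label{nonzero}
The element $z^N\in\pi_{-2N}F(M_+,MU)$ does not have Adams filtration $>s$. In particular it is non-zero.
\end{prop}
\begin{proof}
Put $v_0=2$, and choose polynomial generators of $MU_*$ that include elements $v_1,v_2,\dots$ with $[2](T)\equiv v_iT^{2^i}+\cdots$ modulo $(v_0,\dots,v_{i-1})$. Killing all generators other than $v_1,\dots,v_k$ gives $O=\Z_{(2)}[v_1,\dots,v_k]$. Let $A_0=O[[t_1,\dots,t_k]]$, with $t_i$ of cohomological degree $2$, and filter by powers of $(t)=(t_1,\dots,t_k)$.

First we construct homogeneous elements $g_1,\dots,g_k$ with
\[
g_i\equiv v_{i-1}\pmod{(v_0,\dots,v_{i-2})+(t)}
\]
such that $[2](t_j)=0$ in $A_i=A_0/(g_1,\dots,g_i)$ for $j\le i$. Suppose $g_1,\dots,g_i$ are given. Their initial forms are a regular sequence, so
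\[
\gr A_i=\bigl(O/(v_0,\dots,v_{i-1})\bigr)[t_1,\dots,t_k],
\]
and $A_i$ is a complete domain. The $2^i$ formal sums $\tau$ of subsets of $\{t_1,\dots,t_i\}$ are distinct roots of $[2](T)$ in $A_i$. Therefore
\[
[2](T)=h_i(T)\prod_\tau(T-\tau),
\]
and reduction modulo $(t)$ shows that $h_i(0)\equiv v_i$. For $i<k$, let $g_{i+1}$ be a lift of $h_i(t_{i+1})$.

For $i=k$, compare the coefficients of $T$. We find that $2\in A_k$ has initial form $v_k\Delta$, where $\Delta$ is the product of the non-zero linear forms in $t_1,\dots,t_k$ over $\F$. Note that $\Delta$ has degree $2^{k-1}$ in each variable.

Next let $A=A_k/(t_1^{m+1},\dots,t_k^{m+1},v_k^{s+1})$, so that
\[
\gr A=\F[v_k,t_1,\dots,t_k]/(t_1^{m+1},\dots,t_k^{m+1},v_k^{s+1}).
\]
Write the formal sum $\bar z$ of $t_1,\dots,t_k$ as $\sum\varepsilon_it_i$ with $\varepsilon_i\equiv1$ modulo $(t)$. Then $\bar z^N$ is the sum of the terms
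\[
\binom{N}{a_1,\dots,a_k}\prod_i(\varepsilon_it_i)^{a_i}\qquad(a_i\le m).
\]
The multinomial coefficient has $2$-adic valuation $\sum\alpha(a_i)-\alpha(N)$. Put $y_i=a+2^e-a_i\ge1$, so that $\sum y_i=2^ek$. By subadditivity of $\alpha$,
\[
\alpha(a_i)\ge\alpha(a+2^e-1)-\alpha(y_i-1)\ge\alpha(a)+e-\log_2y_i .
\]
Since $\log_2$ is strictly concave, the valuation exceeds $s$ unless every $a_i$ equals $a$, in which case it is $s$. So $\bar z^N$ has initial form $(v_k\Delta)^s(t_1\cdots t_k)^a$. This is non-zero in $\gr A$ by the choice of $m$.

Finally we realize $A$. Let $\cR=F((\CP^m)^k_+,MU)$, which has homotopy $MU_*[t_1,\dots,t_k]/(t_i^{m+1})$. The discarded generators of $MU_*$ and lifts of $g_1,\dots,g_k$ form a regular sequence of non-zero-divisors, as one sees modulo $(t)$. Let $E$ be the quotient $\cR$-ring spectrum. Then $\pi_*(E/v_k^{s+1})=A$.

The Gysin cofibre sequences identify $F(M_+,MU)$ with the smash product over $\cR$ of the modules $\cR/[2](t_i)$. The unit of $E$ extends over each of them. Multiplying the extensions gives a map
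\[
F(M_+,MU)\to E\to E/v_k^{s+1},
\]
which takes $z^N$ to $\bar z^N\ne0$.

The ring spectrum $E/v_k$ has $\pi_0=\F$ and no positive homotopy. Hence its unit extends from $MU$ to $H\F$, the quotient of $MU$ by $2$ and all the generators. Thus $E/v_k$ is a retract of $H\F\wedge_{MU}E/v_k$, and so is a wedge of suspensions of $H\F$. The spectrum $E/v_k^{s+1}$ is built from $s+1$ such wedges. Every map into it of Adams filtration $>s$ is therefore null.
\end{proof}

\section{Filtration associated with a Stiefel manifold}\label{stiefel}
Let $3\le L<n$ and $B=\SO/\SO(L)$. Then $H^*(B)\subset R$ is polynomial on the $x_j$ with $j\in\cJ_L$. In this section, monomials and their orders refer to these generators. The image of $H^*(B)$ in $H$ is
\[
H_L=\bigotimes_{j\in\cJ_L}\F[x_j]/(x_j^{P_j}),
\]
and $H$ is free over $H_L$ on the products of distinct classes among $x_1,\dots,x_{L-1}$. Let $Y_q$ be the homotopy pull-back of $P^q\Omega B\to B$ along $X\to B$.

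\begin{prop}\label{AR}
If $0\le q<c_L(n)-d_0/L$, then the restriction $H^j(Y_{q+P_L})\to H^j(Y_q)$ is zero for all $j\ge d-d_0$.
\end{prop}
\begin{proof}
Put $\cC=F(B_+,H\F)$ and $T_q=F(P^q\Omega B_+,H\F)$, with $T_q=0$ for $q<0$. For a $\cC$-module $K$, let $K_q=T_q\wedge_{\cC}K$, and let $K_{q,r}$ be the fibre of $K_q\to K_r$. The space $P^i\Omega B$ is obtained from $P^{i-1}\Omega B$ by attaching a cone, so $\cC$ acts on $K_{i,i-1}$ through its augmentation. Hence monomials of order $\ge q-r$ annihilate $\pi_*K_{q,r}$.

Let $K$ be the quotient of $\cC$ by finitely many of the $x_j^{P_j}$, and let $P$ be the largest exponent used, with $P=1$ if $K=\cC$. We prove by induction that, for all $q$:
\begin{enumerate}
\item $\pi_*K_q$ is the sum of the images of $\pi_*K$ and $\pi_*K_{q,q-P}$;
\item the kernel of $\pi_*K\to\pi_*K_q$ is spanned by the monomials of order $>q$.
\end{enumerate}

Let $K=\cC$. The suspensions of the $x_j$ form a simple system of primitive generators of $H^*(\Omega B)$, so $H_*(\Omega B)$ is an exterior algebra. The spectral sequence \cite{RS} of the filtration $\{P^q\Omega B\}$ therefore has an $E_2$-term that is polynomial on classes of filtration one, corresponding to the $x_j$. It collapses, and the induced filtration of $H^*(B)$ is by order. This gives (1) and (2).

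Now let $K'=K/\phi$, where $\phi=x_j^P$ and $P$ is at least as large as the earlier exponents. Multiplication by $\phi$ is injective on $\pi_*K$ and raises order by $P$. By (1), any $\kappa\in\pi_*K_q$ is a sum of elements coming from some $h\in\pi_*K$ and from $\pi_*K_{q,q-P}$, and then $\phi\kappa=\phi h$. So $h_0\in\pi_*K$ dies in $K'_q$ exactly when some $h_0-\phi h$ dies in $K_q$. This proves (2) for $K'$.

For (1), take $\kappa'\in\pi_*K'_q$ and let $\kappa=\partial\kappa'\in\pi_*K_q$, with $h$ as above. Then $\phi\kappa=0$, so $h$ has order $>q-P$ by (2). Hence $\kappa$ comes from an element of $\pi_*K_{q,q-P}$. That element is killed by $\phi$, so it is the boundary of an element of $\pi_*K'_{q,q-P}$. After subtracting the latter, $\kappa'$ comes from $\pi_*K_q$, and (1) for $K$ applies. This completes the induction.

Passing to the colimit, (1) holds with $P=P_L$ for the quotient $K$ by all the $x_j^{P_j}$. These elements vanish in the $\cC$-algebra $Q=F(X_+,H\F)$, so its unit extends over $K$. Multiplying by a basis of $H$ over $H_L$ shows that $Q$ is a wedge of suspensions of $K$. Also $\pi_{-j}Q_q=H^j(Y_q)$ by the Eilenberg--Moore theorem. Thus (1) shows that the image of $H^j(Y_{q+P_L})\to H^j(Y_q)$ comes from $H^j(X)$.

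If $j\ge d-d_0$, then $H^j(X)$ is spanned by multiples of monomials of $H_L$ whose degree is within $d_0$ of the top degree of $H_L$. Such a monomial has order at least $c_L(n)-d_0/L>q$, and so it vanishes on $Y_q$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{proofB}
Keep the notation of Section \ref{euler}. Since $2m+2\le n$, \eqref{fmap} restricts to a map $f:M\to X$, and $d_0=\dim M<kn$. Let $u\in MU^{2N}(X)$ be the Euler class of $N(\xi\otimes\mathbb C)$, so that $f^*u=z^N$. This bundle has a nowhere zero section over any union of $2N$ categorical open sets, so $u$ vanishes on such a union. By Proposition \ref{nonzero}, $\cat(X)\ge2N$.

Let $q$ be the largest integer with $q+sP_L<c_L(n)-kn/L$. It suffices to prove that $\cat(X)>2N+q$, and we may assume $q\ge0$. If this fails, then $X=U\cup V$, where $U$ is a union of $q+1$ categorical open sets and $V$ is a union of $2N$ of them. By Theorem \ref{ganea}, the inclusion of $U$ lifts to $Y_q$.

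As $X$ is parallelizable, the Spanier--Whitehead dual of $f$ is a stable map
\[
f^!:X_+\to Z=\Sigma^dD(M_+).
\]
The spectrum $Z$ is $(d-d_0-1)$-connected. So are the terms of its Adams tower, given by $Z_0=Z$ and $Z_{i+1}=\operatorname{fibre}(Z_i\to H\F\wedge Z_i)$. The obstruction to lifting a map from $Z_i$ to $Z_{i+1}$ thus consists of cohomology classes of degree $\ge d-d_0$.

Start with $(Y_{q+(s+1)P_L})_+\to X_+\to Z$. By Proposition \ref{AR}, each time we lower the index of $Y$ by $P_L$, the map lifts one stage further. So $(Y_q)_+\to Z$ lifts to $Z_{s+1}$, and $U_+\to Z$ has Adams filtration $>s$.

Write $X$ as the union of compact submanifolds $U'\subset U$ and $V'\subset V$ meeting along their common boundary. Since $u$ vanishes on $V'$, Lefschetz duality shows that the Poincar\'e dual of $u$ in $MU_{d-2N}(X)$ comes from $MU_{d-2N}(U')$. Its image under $f^!$ is $f^*u=z^N$. Hence $z^N$ has Adams filtration $>s$, contrary to Proposition \ref{nonzero}. Theorem \ref{thmB} follows.

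\section{Application of Theorems \ref{thmA} and \ref{thmB}}\label{appli}
The values $n\ge11$ not covered by Theorem \ref{thmA} are $2^h+1$ and $2^h+2$ with $h\ge4$. For these, suppose $h\ge12$ and apply Theorem \ref{thmB} with
\[
k=6,\qquad a=3\cdot2^{h-3},\qquad e=h-3,\qquad L=32.
\]
Then $s=10$, $2^{k-1}s=320<2^e$ and $2(a+2^e)=2^h\le n$.

For $j<64$ we have $P_j=2^{h-t}$ when $2^t<j\le2^{t+1}$, and $P_1=2^{h+1}$. So the sixteen odd $j<32$ have $\sum P_j=128\cdot2^{h-5}$, while the sixteen even $j$ with $32\le j<64$ have $\sum P_j=17\cdot2^{h-5}$. Hence $c_{32}(n)=c(n)-111\cdot2^{h-5}$, and
\[
\cat(\SO(n))\ge c(n)+(144-111-6-20)\,2^{h-5}-\tfrac38>c(n)+2 .
\]

Next let $n$ be any large integer. Put $r=\lfloor\log_2n\rfloor$, $\lambda=\lceil\log_2r\rceil$ and
\[
e=r-\lambda,\qquad k=r-3\lambda,\qquad L=r^2 .
\]
Let $a$ be the largest multiple of $2^e$ with $2(a+2^e)\le n$. Then $\alpha(a)\le\lambda$, so $s\le r\lambda\le2^{2\lambda}$ and $2^{k-1}s<2^e$. Using $P_j<2n/j$ for $j<n$, we get
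\[
2ka\ge kn-4n,\qquad\frac{kn}L+sP_L\le3n,\qquad c_L(n)\ge c(n)-\sum_{l<L}\frac{2n}{l}.
\]
The last sum is $O(n\log\log n)$, and $kn=n\log_2n-O(n\log\log n)$. Together with Theorem \ref{thmA}, these two applications of Theorem \ref{thmB} prove the following.

\begin{thm}\label{app}
\textup{(1)} $\cat(\SO(n))\ge c(n)+2$ for every $n\ge11$, except possibly for $n=2^h+1$ and $n=2^h+2$ with $4\le h\le11$.

\textup{(2)} $\cat(\SO(n))\ge c(n)+n\log_2n-O(n\log\log n)$. In particular $\liminf_{n\to\infty}\cat(\SO(n))/c(n)\ge3$.
\end{thm}

\end{document}
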